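\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\CG}{C(\bG)}
\newcommand{\RG}{R(\bG)}
\newcommand{\CKG}{C(\bK\backslash\bG)}
\newcommand{\CTG}{C(T\backslash G_q)}
\newcommand{\Hp}{H^\infty_\phi}
\newcommand{\he}{\hat\varepsilon}
\newcommand{\oti}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\up}{\mathsf{u}}
\newcommand{\dn}{\mathsf{d}}
\newcommand{\sN}{\mathsf{N}}

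\begin{document}

\title[Poisson boundaries and quantum Schubert cells]
{Poisson boundaries of non-invariant random walks and quantum Schubert cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_q$ be the $q$-deformation of a simply connected semisimple compact Lie
group. We prove that the Poisson boundary of every generating normal state on
the dual of $G_q$ is a quantum Schubert cell. Neither invariance nor a moment
condition is assumed. When the first moment is finite, we compute the cell from
the drift. Every cell occurs, and the big cell gives Tomatsu's theorem on
invariant states. The proof rests on a Poisson formula for all compact quantum
groups whose function algebra is of type~I. We also show that co-amenability
and commutativity of the fusion rules, which suffice for invariant states, do
not imply such a formula for general states.
\end{abstract}

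\maketitle

\section{Introduction}

Let $\bG$ be a compact quantum group. A random walk on the dual $\widehat\bG$
is given by a normal state $\phi$ on the group algebra
$\RG=\ell^\infty(\widehat\bG)$. Its bounded harmonic elements form a
von Neumann algebra $H^\infty(\widehat\bG,\phi)$, the Poisson boundary of Izumi
\cite{I1}.

Much is known when $\phi$ is generating and \emph{invariant} under the adjoint
action of $\bG$, that is, when it comes from a generating measure on
$\Irr(\bG)$. The boundary was identified with the quantum flag manifold by
Izumi for $SU_q(2)$, and by Izumi, Neshveyev and Tuset for $SU_q(N)$
\cite{INT}. Tomatsu \cite{T1} proved that it is $L^\infty(\bK\backslash\bG)$
whenever $\bG$ is co-amenable with commutative fusion rules, where $\bK$ is the
maximal quantum subgroup of Kac type. Commutativity can be replaced by
ergodicity of the measure, and Neshveyev and Yamashita extended the theory to
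tensor categories \cite{NY1,NY2}. See also \cite{DV,HHN}.

All these results use the action of $\bG$ on the boundary, which is not
available when $\phi$ is not invariant. For general states there are Biane's
Choquet--Deny theorem for duals of compact groups \cite{Bi} and structural
results such as \cite{KNR,AJ}. However, we know of no earlier description of
the boundary of a general state, even for $SU_q(2)$.

This paper asks whether Tomatsu's theorem survives without invariance. The Haar
state must then be replaced by a $\phi$-stationary state $\nu$, with its
Poisson integral $\Theta_\nu$. We obtain a complete positive answer for
$q$-deformations and a negative answer in general.

Our starting point is a Poisson formula (Theorem~\ref{thm:typeI}). For a
representation $\pi$ of the universal function algebra $\CG$, let
$M_\pi\subset B(\cH_\pi)$ be the set of operators fixed by all normal
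$\widehat\bG$-equivariant unital completely positive maps on $B(\cH_\pi)$.

\medskip\noindent\textbf{Theorem 1.}
Assume that $\CG$ is of type I, and let $\phi$ be any generating normal state.
Then there is an irreducible representation $\pi$ of $\CG$, with a unique
normal stationary state $\nu$ on $B(\cH_\pi)$, such that $M_\pi$ is a
von Neumann subalgebra of $\pi(\CKG)''$ and
$\Theta_\nu\colon M_\pi\to H^\infty(\widehat\bG,\phi)$ is an isomorphism.
\medskip

Now let $G$ be a simply connected semisimple compact Lie group with maximal
torus $T$ and Weyl group $W$, and let $0<q<1$. The irreducible representations
$\pi_w$ of $\CTG$ are indexed by $w\in W$. We call the factors
$\pi_w(\CTG)''=B(\cH_w)$ the \emph{quantum Schubert cells}. Write
$v\preceq w$ if $\ell(w)=\ell(wv^{-1})+\ell(v)$. The central result of the
paper is Theorem~\ref{thm:cell}.

\medskip\noindent\textbf{Theorem 2.}
For every generating normal state $\phi$ on $R(G_q)$ there is a unique
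$w=w_\phi\in W$ with the following properties.
\begin{enumerate}
\item The cell $B(\cH_v)$ has a normal stationary state $\nu_v$ if and only if
$v\preceq w$. These states are the vertices of the simplex of all stationary
states on $\CTG$.
\item The Poisson integral
$\Theta_{\nu_w}\colon B(\cH_w)\to H^\infty(\widehat{G_q},\phi)$ is an
equivariant isomorphism.
\end{enumerate}
\medskip

For invariant $\phi$, the element $w_\phi$ is the longest one, and (2) is
Tomatsu's identification of the boundary with $L^\infty(T\backslash G_q)$. In
general the cell depends on $\phi$. Let $m_\phi$ be the mean weight of $\phi$.
The next formula also covers the walls of the Weyl chambers
(Theorem~\ref{thm:drift}).

\medskip\noindent\textbf{Theorem 3.}
If $\phi$ has finite first moment, then for every positive root $\alpha$,
\[
w_\phi\,\alpha<0\iff (m_\phi,\alpha)>0.
\]
Every element of $W$ equals $w_\phi$ for some finitely supported $\phi$.
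\medskip

The dual of $G_q$ quantizes the solvable group $AN$ in the Iwasawa
decomposition of $G_\C$. Thus Theorem~3 is a quantum counterpart of the results
of Azencott \cite{Az} and Raugi \cite{Ra} on solvable Lie groups.

Finally, the type I assumption cannot be exchanged for the assumptions of
\cite{T1} (Theorem~\ref{thm:counter}).

\medskip\noindent\textbf{Theorem 4.}
Let $\bG=\prod_{n=1}^\infty SU_q(2)$, which is co-amenable and has commutative
fusion rules. There is a generating normal state $\phi$ such that, for every
stationary state $\nu$ on $\CKG$ or on $\CG$, the range of $\Theta_\nu$ is not
weakly dense in $H^\infty(\widehat\bG,\phi)$.
\medskip

As in \cite{INT,T1}, we construct an inverse of the Poisson integral. We do so
by extending the harmonic state to a stationary state on a crossed product, in
the spirit of \cite{FG,HK}. We also use the known principle that uniqueness of
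a stationary state forces rigidity of equivariant maps; see \cite{HK,KKSV} and
\cite[Theorem 4.1]{DP}. Theorem~3 is proved by viewing a cell as a series of
queues, and the stability condition is modelled on that of Loynes \cite{Lo}.
Theorem~4 is related to the secret sharing phenomenon for products of groups,
found by Kaimanovich and studied by Alpeev \cite{Al}.

\medskip\noindent\textbf{Notations.}
We abbreviate ``unital completely positive'' to ucp. Homomorphisms of operator
algebras are unital and $*$-preserving, and ``weak'' refers to the
$\sigma$-weak topology. Spectral projections of a self-adjoint operator $A$ are
written as $1_{A>L}$, and so on.

\section{Preliminaries}

\subsection{Compact quantum groups and their duals.}
We refer to \cite{NTb} and \cite[Section 2]{T1}. The set $\Irr(\bG)$ is assumed
to be countable. Let $A(\bG)$ be the Hopf $*$-algebra of matrix coefficients,
$\delta$ its coproduct, and $\CG$ its enveloping $C^*$-algebra. For
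$s\in\Irr(\bG)$ we fix a unitary representative $U^s\in B(H_s)\oti A(\bG)$, and
we put $V=(U^s)_s$.

The von Neumann algebra $\RG=\bigoplus_s B(H_s)$ has minimal central
projections $1_s$, a counit $\he$, and a coproduct $\Delta$ determined by
$(\Delta\oti\id)(V)=V_{13}V_{23}$. In the regular representations on
$L^2(\bG)$ we have $\Delta(x)=V^*(1\oti x)V$.

Let $\bK$ be the maximal quantum subgroup of Kac type \cite[Appendix A]{So},
with restriction map $r_\bK$ and Haar state $h_\bK$. The algebra $\CKG$ is the
range of the conditional expectation $(h_\bK r_\bK\oti\id)\circ\delta$ on
$\CG$.

\subsection{Actions of the dual.}
An action of $\widehat\bG$ on a von Neumann algebra $N$ is a normal
homomorphism $\beta\colon N\to\RG\oti N$ with
$(\id\oti\beta)\beta=(\Delta\oti\id)\beta$ and $(\he\oti\id)\beta=\id$. It is
\emph{ergodic} if only scalars satisfy $\beta(x)=1\oti x$.

A homomorphism $\pi\colon\CG\to N$ defines an action
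\[
\beta_\pi(x)=V_\pi^*(1\oti x)V_\pi,\qquad V_\pi=(\id\oti\pi)(V),
\]
whose fixed point algebra is $\pi(\CG)'\cap N$. Put
$\sigma\bt\pi=(\sigma\oti\pi)\circ\delta$. Then
$V_{\sigma\bt\pi}=(V_\sigma)_{12}(V_\pi)_{13}$, and hence
\begin{equation}\label{eq:embed}
\beta_{\sigma\bt\pi}(1\oti x)=\beta_\pi(x)_{13}.
\end{equation}
The formula $\beta(a)=V^*(1\oti a)V$, read in each block $B(H_s)$, also defines
actions on the $C^*$-algebras $\CG$ and $\CKG$.

For a normal state $\omega$ on $\RG$ and a state $\nu$ on an algebra with an
action $\beta$, we set
\[
\omega*\nu=(\omega\oti\nu)\circ\beta,\qquad
\Theta_\nu=(\id\oti\nu)\circ\beta .
\]
The \emph{Poisson integral} $\Theta_\nu$ is a ucp map into $\RG$. It satisfies
$\Delta\Theta_\nu=(\id\oti\Theta_\nu)\beta$ and $\he\Theta_\nu=\nu$.

\subsection{Poisson boundaries.}
A normal state $\phi$ on $\RG$ is \emph{generating} if the state
$\bar\phi=\sum_{n\ge1}2^{-n}\phi^{*n}$ is faithful. Throughout, $\phi$ is such
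a state. A state $\nu$ is \emph{stationary} if $\phi*\nu=\nu$.

Put $P_\phi=(\id\oti\phi)\circ\Delta$ and
\[
\Hp=H^\infty(\widehat\bG,\phi)=\{x\in\RG\mid P_\phi(x)=x\}.
\]
This operator system is a von Neumann algebra under the product
$x\cdot y=\lim_n P_\phi^n(xy)$, where the limit is strong \cite{I1,I2}. Since
$\Delta P_\phi=(\id\oti P_\phi)\Delta$, the coproduct restricts to an action on
$\Hp$. Applying $\id\oti\he$ shows that this action is ergodic. On $\Hp$ we
have $\he=\phi=\bar\phi$, so $\he$ is a faithful normal stationary state there.
If $\nu$ is stationary, then $\Theta_\nu$ takes values in $\Hp$, because
$P_\phi\Theta_\nu=\Theta_{\phi*\nu}$.

The next two lemmas are standard for groups; see for example \cite{BH}.

\begin{lem}\label{lem:support}
The support $p$ of a normal stationary state $\nu$ for $\beta_\pi$ commutes
with $\pi(\CG)$.
\end{lem}
\begin{proof}
We have $(\bar\phi\oti\nu)(\beta_\pi(1-p))=0$, and the support of
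$\bar\phi\oti\nu$ is $1\oti p$. Hence $(1\oti(1-p))V_\pi(1\oti p)=0$. Thus
$(1-p)\pi(a)p=0$ for all $a$ in the $*$-algebra $A(\bG)$.
\end{proof}

\begin{lem}\label{lem:unique}
An ergodic action with a faithful normal stationary state $\nu$ has no other
normal stationary state.
\end{lem}
\begin{proof}
Put $S=(\phi\oti\id)\circ\beta$. If $S(x)=x$, then
$(\bar\phi\oti\id)\beta(x)=x$, and so
$(\bar\phi\oti\nu)(|\beta(x)-1\oti x|^2)=0$. Hence $x$ is a scalar. For any
$y$, each weak cluster point of the Ces\`aro means of $S^k(y)$ is fixed by $S$,
so it equals $\nu(y)1$. A normal stationary state therefore takes the value
$\nu(y)$ at $y$.
\end{proof}

In particular, if $\pi$ is irreducible, then $B(\cH_\pi)$ has at most one
normal stationary state, and such a state is faithful.

\section{A Poisson formula for quantum groups of type I}

We embed the boundary in an algebra on which the action is inner.

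\begin{defn}
An \emph{inner extension} $(N,\pi,\iota,\nu)$ of $\Hp$ consists of
\begin{enumerate}
\item a von Neumann algebra $N$ and a homomorphism $\pi\colon\CG\to N$,
\item a normal homomorphism $\iota\colon\Hp\to N$ with
$\beta_\pi\iota=(\id\oti\iota)\Delta$,
\item a faithful normal stationary state $\nu$ for $\beta_\pi$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:rigid}
\begin{enumerate}
\item The identity is the only normal equivariant ucp map on $\Hp$.
\item For an inner extension, $\iota$ is the only normal equivariant ucp map
from $\Hp$ to $N$.
\end{enumerate}
\end{lem}
\begin{proof}
(1). Let $\Phi$ be such a map. Lemma~\ref{lem:unique} gives $\he\Phi=\he$.
Hence
\[
\Phi=(\id\oti\he)\Delta\Phi=(\id\oti\he\Phi)\Delta=\id.
\]

(2). Let $\Phi\colon\Hp\to N$ be such a map. By (1),
$\Theta_\nu\Phi=\Theta_\nu\iota=\id$. In particular, $\iota(\Hp)$ lies in the
multiplicative domain of $\Theta_\nu\colon N\to\Hp$. The Schwarz inequality for
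$\Phi$ now gives
\[
\Theta_\nu\bigl(|\Phi(x)-\iota(x)|^2\bigr)
=\Theta_\nu\bigl(\Phi(x)^*\Phi(x)\bigr)-x^*\cdot x
\le\Theta_\nu\Phi(x^*\cdot x)-x^*\cdot x=0 .
\]
Since $\he\Theta_\nu=\nu$ is faithful, $\Phi(x)=\iota(x)$.
\end{proof}

\begin{lem}\label{lem:exist}
There is an inner extension in which $N$ is a factor generated by $\pi(\CG)$
and $\iota(\Hp)$.
\end{lem}
\begin{proof}
In $B(L^2(\bG))\oti\Hp$, let $\pi_0$ be the regular representation on the first
leg and let $\iota_0=\Delta$. Then
$\beta_{\pi_0}\iota_0=(\id\oti\iota_0)\Delta$. Writing
$\Delta_s(x)=(1_s\oti1)\Delta(x)$, we obtain
\[
\iota_0(x)\pi_0(U^s_{ij})=\sum_k\pi_0(U^s_{ik})\,\iota_0(\Delta_s(x)_{kj}).
\]
So $\pi_0(A(\bG))\iota_0(\Hp)$ is total in the $C^*$-algebra $\mathcal A$
generated by the two ranges.

The set of states $\omega$ on $\mathcal A$ with $\omega\iota_0=\he$ is
non-empty, convex and weak$^*$ compact. The continuous affine map
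$\omega\mapsto\phi*\omega$ preserves it. Its fixed points therefore form a
non-empty compact convex set $\Sigma$. Take an extreme point of $\Sigma$, with
GNS representation $\varrho$ and cyclic vector $\xi$. Put
$N=\varrho(\mathcal A)''$, $\pi=\varrho\pi_0$ and $\iota=\varrho\iota_0$. The
vector state $\nu$ of $\xi$ is stationary on $N$ by normality.

We first check that $\iota$ is normal. The vectors
$\pi(U^s_{ij})\iota(y)\xi$ are total, and
\[
\sum_i\bigl\langle\iota(x)\pi(U^s_{ij})\iota(y)\xi,\,
\pi(U^s_{ij})\iota(y)\xi\bigr\rangle
=\he\bigl(y^*\cdot\Delta_s(x)_{jj}\cdot y\bigr).
\]
As a functional of $x$, each summand is positive and dominated by a normal
functional. So it is normal, and hence so is $\iota$. By
Lemma~\ref{lem:rigid}\,(1), $\Theta_\nu\iota=\id$.

Next let $p$ be the support of $\nu$. It commutes with $\pi(\CG)$ by
Lemma~\ref{lem:support}, and hence $\Theta_\nu(pyp)=\Theta_\nu(y)$ for
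$y\in N$. For $x\in\Hp$, the Schwarz inequality gives
\[
x^*\cdot x=\Theta_\nu\bigl(p\iota(x)^*\iota(x)p\bigr)
\ge\Theta_\nu\bigl(p\iota(x)^*p\,\iota(x)p\bigr)\ge x^*\cdot x .
\]
Applying $\he$, we find $(1-p)\iota(x)p=0$. Thus $p$ is central in $N$. It
fixes the cyclic vector $\xi$, so $p=1$.

Finally, let $z\neq0,1$ be a central projection of $N$. The normalizations of
$\nu(z\,\cdot)$ and $\nu((1-z)\,\cdot)$ are distinct normal stationary states.
By Lemma~\ref{lem:unique}, both restrict to $\he$ on $\Hp$, so they define
points of $\Sigma$. This contradicts extremality.
\end{proof}

\begin{lem}\label{lem:inside}
Let $(N,\pi,\iota,\nu)$ be an inner extension. If $L=\pi(\CG)''$ is of type~I,
then $\iota(\Hp)\subset L$.
\end{lem}
\begin{proof}
For a unitary $z$ in the center $Z(L)$, the map $\Ad z$ is equivariant, so
$\Ad z\circ\iota=\iota$ by Lemma~\ref{lem:rigid}\,(2). Thus $\iota(\Hp)$ is
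contained in $N_1=Z(L)'\cap N$.

Write $L=\bigoplus_n B(\cK_n)\oti Z_n$ with $Z_n$ abelian. Then
$N_1=\bigoplus_n B(\cK_n)\oti Q_n$, where $Q_n$ is $\sigma$-finite and contains
$Z_n$ in its center. Modular automorphisms fix the center, so Takesaki's
theorem gives normal conditional expectations $Q_n\to Z_n$. We obtain a normal
conditional expectation $E\colon N_1\to L$. It is equivariant because it is
$L$-bimodular. Hence $E\iota=\iota$ by Lemma~\ref{lem:rigid}\,(2).
\end{proof}

\begin{thm}\label{thm:typeI}
Assume that $\CG$ is of type I, and let $\phi$ be a generating normal state.
Then there is an irreducible representation $\pi$ of $\CG$ such that
\begin{enumerate}
\item $B(\cH_\pi)$ has a unique normal stationary state $\nu$,
\item $M_\pi$ is a von Neumann algebra, and $\Theta_\nu\colon M_\pi\to\Hp$ is
an equivariant isomorphism,
\item $M_\pi\subset\pi(\CKG)''$.
\end{enumerate}
\end{thm}
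\begin{proof}
(1). Take the inner extension of Lemma~\ref{lem:exist}. By
Lemma~\ref{lem:inside}, $N=\pi(\CG)''$. This is a factor of type I, so we may
assume that $N=B(\cH_\pi)$ with $\pi$ irreducible. Uniqueness follows from
Lemma~\ref{lem:unique}.

(2). Lemma~\ref{lem:rigid}\,(2) shows that $\iota(\Hp)\subset M_\pi$.
Conversely, every element of $M_\pi$ is fixed by $\iota\Theta_\nu$. Thus
$M_\pi=\iota(\Hp)$, and $\Theta_\nu$ is the inverse of $\iota$.

(3). Put $N'=L^\infty(\bK)\oti B(\cH_\pi)$ and $\pi'=r_\bK\bt\pi$. Let
$(u_{ij})$ be a finite dimensional unitary representation of $\bK$. Since $\bK$
is of Kac type, $h_\bK$ is a trace and the transpose of $(u_{ij})$ is unitary.
Hence $\sum_k h_\bK(u_{ki}^*zu_{kj})=\delta_{ij}h_\bK(z)$ for
$z\in L^\infty(\bK)$. It follows that $h_\bK\oti\id\colon N'\to B(\cH_\pi)$ is
equivariant.

By this and \eqref{eq:embed}, $(N',\pi',1\oti\iota,h_\bK\oti\nu)$ is an inner
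extension. Lemma~\ref{lem:inside} gives $1\oti M_\pi\subset\pi'(\CG)''$. Now
apply $h_\bK\oti\id$.
\end{proof}

\begin{rem}
If $\bG$ is of Kac type and $\CG$ is of type I, then (3) shows that $\Hp=\C$
for every $\phi$. We prove below that equality holds in (3) for $G_q$. We do
not know whether it holds for every quantum group of type~I.
\end{rem}

\section{Application to $q$-deformed compact Lie groups}

\subsection{Representations of the function algebra.}
We use the conventions of \cite[Section 2]{NT}. The irreducible modules
$H_\lambda$ of $G_q$ are indexed by dominant weights, and $H_\lambda(\mu)$
denotes a weight space. The simple roots are $\alpha_i$, the simple reflections
are $s_i$, and $q_i=q^{(\alpha_i,\alpha_i)/2}$.

In an orthonormal basis $\xi_+,\xi_-$ of weights $\pm1$, the fundamental
representation of $SU_q(2)$ is
$\bigl(\begin{smallmatrix}a&-qc^*\\ c&a^*\end{smallmatrix}\bigr)$. The algebra
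$C(SU_q(2))$ acts on $\ell^2=\ell^2(\Z_+)$ by
\begin{equation}\label{eq:rho}
\rho(a)e_n=\sqrt{1-q^{2n}}\,e_{n-1},\qquad \rho(c)e_n=-q^ne_n .
\end{equation}
Composing with the restriction map $C(G_q)\to C(SU_{q_i}(2))$ gives a
representation $\pi_i$. For a reduced expression $w=s_{i_1}\cdots s_{i_k}$, put
$\pi_w=\pi_{i_1}\bt\cdots\bt\pi_{i_k}$, acting on $\cH_w=(\ell^2)^{\oti k}$. We
write $V_i$ and $V_w$ for $V_{\pi_i}$ and $V_{\pi_w}$. Each $t\in T$ defines a
character $\chi_t$ of $C(G_q)$.

We need the following results of Soibelman \cite{KS} and of Stokman and
Dijkhuizen \cite[Theorem 5.9]{SD}; see also \cite[Sections 2 and 3]{NT} and
\cite{T2}.
\begin{itemize}
\item[(S1)] The class of $\pi_w$ is independent of the reduced expression. The
algebra $C(G_q)$ is of type I. The representations $\pi_w\bt\chi_t$,
$(w,t)\in W\times T$, form a complete list of mutually inequivalent irreducible
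representations.
\item[(S2)] The restrictions of the $\pi_w$ form a complete list of mutually
inequivalent irreducible representations of $\CTG$.
\end{itemize}

We call a representation $\zeta$ of $C(G_q)$ \emph{toral} if it factors through
$C(T)$. In this case $(\zeta\bt\pi)(b)=1\oti\pi(b)$ for $b\in\CTG$.

\begin{lem}\label{lem:grading}
There is a grading $\cH_w=\bigoplus_\kappa\cH_w(\kappa)$ by the root lattice
such that $V_w$ maps $H_\lambda(\mu)\oti\cH_w(\kappa)$ into the sum of the
spaces $H_\lambda(\mu')\oti\cH_w(\kappa')$ with
\[
\mu'+\kappa'=w\mu+\kappa .
\]
In particular, $\chi_t\bt\pi_w\cong\pi_w\bt\chi_{w^{-1}(t)}$.
\end{lem}
\begin{proof}
For $SU_q(2)$, the unitary $V_\rho$ can connect weight $h$ and level $n$ to
weight $h'$ and level $n'$ only if
\begin{equation}\label{eq:rankone}
h'+2n'=-h+2n .
\end{equation}
Indeed, this holds for the fundamental representation by \eqref{eq:rho}, and it
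passes to tensor powers and their subrepresentations. Decomposing $H_\lambda$
into $\alpha_i$-strings, we get the rule $\mu'+n'\alpha_i=s_i\mu+n\alpha_i$ for
$V_i$.

If $w=s_iv$ with $\ell(w)>\ell(v)$, give $e_n\oti\cH_v(\kappa)$ the degree
$n\alpha_i+s_i\kappa$. The first assertion follows by induction from
$V_w=(V_i)_{12}(V_v)_{13}$.

Let $Z_t$ act on $\cH_w(\kappa)$ as $\kappa(t)$. Then
$(t\oti Z_t)V_w=V_w(w^{-1}(t)\oti Z_t)$, which is the second assertion.
\end{proof}

Taking direct integrals, we see that for toral $\zeta$ there is a toral
$\zeta'$ with $\pi_w\bt\zeta\cong\zeta'\bt\pi_w$. Moreover, by (S1) and the
disintegration theory of type I algebras \cite[Chapter 8]{Di}, every
representation of $C(G_q)$ on a separable space has the form
\begin{equation}\label{eq:decomp}
\sigma\cong\bigoplus_{u\in W}\zeta_u\bt\pi_u,\qquad
\zeta_u\text{ toral or zero}.
\end{equation}

\begin{lem}\label{lem:product}
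For $u,v\in W$ there are $y\succeq v$ and a toral $\zeta$ such that
$\pi_u\bt\pi_v\cong\zeta\bt\pi_y$.
\end{lem}
\begin{proof}
We first check that $(\rho\bt\rho)(c)$ is injective. Since
$\delta(c)=c\oti a+a^*\oti c$, a vector $\sum x_{m,n}e_m\oti e_n$ in the kernel
satisfies
\[
q^m\sqrt{1-q^{2n+2}}\,x_{m,n+1}+q^n\sqrt{1-q^{2m}}\,x_{m-1,n}=0 .
\]
Hence $x_{m,n}=0$ for $n>m$, and $|x_{m+1,n+1}|\ge|x_{m,n}|$ for $n\le m$.
Square summability forces the vector to be zero.

Toral representations annihilate $c$. So \eqref{eq:decomp} for $SU_{q_i}(2)$
shows that $\pi_i\bt\pi_i\cong\zeta\bt\pi_i$ with $\zeta$ toral. Consequently,
$\pi_i\bt\pi_y$ is equivalent to $\pi_{s_iy}$ if $\ell(s_iy)>\ell(y)$, and to
$\zeta\bt\pi_y$ otherwise. The lemma follows by induction on $\ell(u)$, moving
toral factors to the left.
\end{proof}

\subsection{Equivariant maps between cells.}
We use an equivariant form of the Stinespring dilation, valid for any compact
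quantum group.

\begin{lem}\label{lem:stinespring}
Let $\pi,\pi'$ be representations of $\CG$ on separable spaces, and let
$\Phi\colon B(\cH_\pi)\to B(\cH_{\pi'})$ be a normal equivariant ucp map. Then
there are a representation $\sigma$ on a separable space $\cK$ and an isometry
$J\colon\cH_{\pi'}\to\cK\oti\cH_\pi$ intertwining $\pi'$ with $\sigma\bt\pi$,
such that $\Phi(x)=J^*(1\oti x)J$.
\end{lem}
\begin{proof}
Let $(\cK,J)$ be the minimal Stinespring dilation of $\Phi$. For a finite
dimensional unitary representation $U$ of $\bG$, write
$U_\pi=(\id\oti\pi)(U)$. By equivariance, the isometries $(1\oti J)U_{\pi'}$
and $(U_\pi)_{13}(1\oti J)$ are dilations of the same map
$B(\cH_\pi)\to B(H_U\oti\cH_{\pi'})$. The first one is minimal. Hence there is
a unique isometry $Y^U\in B(H_U\oti\cK)$ with
\begin{equation}\label{eq:Y}
Y^U_{12}(1\oti J)U_{\pi'}=(U_\pi)_{13}(1\oti J).
\end{equation}
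Minimality also shows that $Y^U$ is natural in $U$, that it equals $1$ for the
trivial representation, and that $Y^{U\oti U'}=Y^{U'}_{23}Y^U_{13}$.

Therefore $(\id\oti\sigma)(U)=(Y^U)^*$ defines a unital multiplicative linear
map $\sigma\colon A(\bG)\to B(\cK)$. Since $U$ is invertible, so is $Y^U$. Thus
$Y^U$ is unitary and $\sigma$ preserves the involution. Finally, \eqref{eq:Y}
says that $J$ is an intertwiner.
\end{proof}

\begin{lem}\label{lem:maps}
A normal equivariant ucp map $B(\cH_v)\to B(\cH_w)$ exists if and only if
$v\preceq w$. It is then the map $x\mapsto1\oti x$, under the identification
$\pi_w\cong\pi_{wv^{-1}}\bt\pi_v$.
\end{lem}
\begin{proof}
Existence for $v\preceq w$ follows from \eqref{eq:embed}. Conversely, given
such a map, take $\sigma$ and $J$ from the previous lemma and decompose
$\sigma$ as in \eqref{eq:decomp}. Suppose that the component of $J$ in
$\varrho=\zeta_u\bt\pi_u\bt\pi_v$ is non-zero. Then $\varrho$ contains $\pi_w$.
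By Lemma~\ref{lem:product}, the restriction of $\varrho$ to $\CTG$ is a
multiple of $\pi_y$ for some $y\succeq v$. By (S2), $w=y\succeq v$.

By Lemma~\ref{lem:grading},
$\varrho\cong\chi_{t^{-1}}\bt\varrho\bt\chi_{(uv)^{-1}(t)}$ for every $t\in T$.
So $\varrho$ also contains
\[
\chi_{t^{-1}}\bt\pi_w\bt\chi_{(uv)^{-1}(t)}\cong\chi_{f(t)}\bt\pi_w,
\qquad f(t)=t^{-1}\cdot\bigl(w(uv)^{-1}\bigr)(t).
\]
A representation on a separable space contains only countably many inequivalent
irreducible ones. By (S1), the endomorphism $f$ of the connected group $T$ has
countable range, so it is trivial. Hence $u=wv^{-1}$.

Thus $J$ has only one non-zero component, and it intertwines $\pi_w$ with
$\zeta_u\bt\pi_w$. Restricting to $\CTG$ and using (S2), we get
$J\xi=\eta\oti\xi$ for a unit vector $\eta$. This proves the formula for the
map.
\end{proof}

\begin{thm}\label{thm:cell}
Let $\phi$ be a generating normal state on $R(G_q)$. There is a unique
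$w=w_\phi\in W$ such that the following statements hold.
\begin{enumerate}
\item $B(\cH_v)$ has a normal stationary state if and only if $v\preceq w$.
This state $\nu_v$ is unique and faithful.
\item $\Theta_{\nu_w}\colon B(\cH_w)\to\Hp$ is an equivariant isomorphism.
\item The stationary states on $\CTG$ form a simplex with vertices
$\nu_v\circ\pi_v$, $v\preceq w$.
\end{enumerate}
\end{thm}
\begin{proof}
Write the representation in Theorem~\ref{thm:typeI} as $\pi=\chi_t\bt\pi_w$.
Then $\beta_\pi=\beta_{\pi_w}$ by \eqref{eq:embed}. Lemma~\ref{lem:maps} with
$v=w$ gives $M_\pi=B(\cH_w)$, which proves (2).

If $v\preceq w$, then $\nu_w$ restricts to a normal stationary state on
$1\oti B(\cH_v)$. Conversely, if $\nu_v$ exists, we apply Lemma~\ref{lem:maps}
to $\Theta_{\nu_w}^{-1}\Theta_{\nu_v}$ and get $v\preceq w$. Together with
Lemmas \ref{lem:support} and \ref{lem:unique}, this proves (1), which
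determines $w$.

The algebra $\CTG$ is of type I, with finite spectrum by (S2). So each of its
states is uniquely of the form $\sum_v\omega_v\circ\pi_v$ with $\omega_v$
normal and positive. By uniqueness, it is stationary if and only if
$\phi*\omega_v=\omega_v$ for all $v$. Hence (3) follows from (1).
\end{proof}

\begin{rem}
If $\phi$ is invariant, the Haar state is stationary \cite[Lemma 3.8]{I1}. Its
restriction to $\CTG$ is normal in $\pi_{w_0}$, where $w_0$ is the longest
element \cite{T2}. Hence $w_\phi=w_0$, and we recover the isomorphism
$L^\infty(T\backslash G_q)\cong\Hp$ of \cite{T1}.
\end{rem}

\subsection{The drift.}
Let $p_\mu\in R(G_q)$ be the projection onto the vectors of weight $\mu$. In
this subsection we assume that $\phi$ has \emph{finite first moment}, that is,
$\sum_\lambda\phi(1_\lambda)|\lambda|<\infty$. Then so does every $\phi^{*n}$.
The \emph{drift} of $\phi$ is
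\[
m_\phi=\sum_\mu\phi(p_\mu)\,\mu .
\]
Since weights add in tensor products, $\mu\mapsto\phi^{*n}(p_\mu)$ is the law
at time $n$ of a classical random walk whose steps have mean $m_\phi$.

Fix $v\in W$ and $v'=s_iv$ with $\ell(v')>\ell(v)$. Put
\[
\gamma=v^{-1}\alpha_i,\qquad d=(m_\phi,\gamma^\vee).
\]
We identify $\cH_{v'}$ with $\ell^2\oti\cH_v$ and omit leg numbers, so that
$V_{v'}=V_iV_v$. Define self-adjoint operators
\begin{gather*}
X=\sum_\mu(\mu,\alpha_i^\vee)p_\mu,\qquad Z=\sum_\mu(\mu,\gamma^\vee)p_\mu,\\
A=V_v^*XV_v,\qquad B=V_{v'}^*XV_{v'} .
\end{gather*}
On the block $\lambda$ they have norm $O(|\lambda|)$, so they are integrable
for all the states used below.

Let $\sN e_n=ne_n$ on $\ell^2$, and let $D_y$ act on $\cH_y(\kappa)$ as
$(\kappa,\alpha_i^\vee)$. Lemma~\ref{lem:grading} and \eqref{eq:rankone} give
\begin{align}
A+V_v^*D_vV_v&=Z+D_v,\label{eq:A}\\
B+V_{v'}^*D_{v'}V_{v'}&=-Z+D_{v'},\label{eq:B}\\
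B+2V_{v'}^*\sN V_{v'}&=-A+2\sN.\label{eq:N}
\end{align}
In each of these six sums, the two terms commute strongly.

\begin{lem}\label{lem:mean}
Let $\omega$ be a normal state on $B(\cH_{v'})$. If its restriction to
$B(\cH_v)$ is stationary, then $(\phi^{*n}\oti\omega)(A)=nd$. If $\omega$ is
stationary, then also $(\phi^{*n}\oti\omega)(B)=-nd$.
\end{lem}
\begin{proof}
Put $\psi=\phi^{*n}\oti\omega$ and $f_L(x)=\max(-L,\min(x,L))$. By
stationarity, $D=D_v$ and $D'=V_v^*D_vV_v$ have the same law under $\psi$. So
\eqref{eq:A} gives
\[
\psi\bigl(f_L(A+D')-f_L(D')\bigr)=\psi\bigl(f_L(Z+D)-f_L(D)\bigr).
\]
The two integrands are dominated by $|A|$ and $|Z|$. Letting $L\to\infty$, we
get $\psi(A)=\psi(Z)=nd$. For $B$, use \eqref{eq:B} in the same way.
\end{proof}

\begin{lem}\label{lem:suff}
If $B(\cH_v)$ has a normal stationary state and $d>0$, then $B(\cH_{v'})$ has
one too.
\end{lem}
\begin{proof}
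Let $\omega_0$ be the tensor product of the vector state of $e_0$ with $\nu_v$.
Put $\omega_k=\phi^{*k}*\omega_0$ and $\bar\omega_n=n^{-1}\sum_{k<n}\omega_k$.
By \eqref{eq:embed}, each $\omega_k$ restricts to $\nu_v$. By \eqref{eq:N},
Lemma~\ref{lem:mean} and induction, $\omega_k(\sN)$ is finite and
\[
2\omega_{k+1}(\sN)-2\omega_k(\sN)=-2d-(\phi\oti\omega_k)(B-A).
\]
Since $\omega_n(\sN)\ge0=\omega_0(\sN)$, summation gives
\begin{equation}\label{eq:reflect}
(\phi\oti\bar\omega_n)(B-A)\le-2d .
\end{equation}

The operator $K_\lambda=V_i^*XV_i-X$ on $H_\lambda\oti\ell^2$ is compact.
Indeed, $\rho(c)$ is compact, so $\pi_i$ is toral modulo compact operators. The
projection $r_L=1_{\sN\le L}$ commutes with $V_v$. Therefore
\[
|(\phi\oti\bar\omega_n)(B-A)|\le\sum_\lambda\phi(1_\lambda)
\bigl(\|K_\lambda\|\,\bar\omega_n(r_L)+\|K_\lambda-r_LK_\lambda r_L\|\bigr).
\]
As $\|K_\lambda\|=O(|\lambda|)$, the sum of the second terms is less than $d$
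for large $L$. For such $L$, \eqref{eq:reflect} implies
$\inf_n\bar\omega_n(r_L)>0$. The restriction of $\bar\omega_n$ to $B(\cH_v)$ is
a fixed normal state. Hence $\inf_n\bar\omega_n(r_L\oti f)>0$ for some finite
rank projection $f$ on $\cH_v$.

A weak$^*$ cluster point $\omega$ of $(\bar\omega_n)$ is thus a stationary
state with non-zero normal part $\omega'$. The functional $\phi*\omega'$ is
normal and dominated by $\omega$, so $\phi*\omega'\le\omega'$. Both have the
same value at $1$, so they are equal.
\end{proof}

For the converse we must also exclude $d=0$. We use an operator inequality
whose constant is independent of $\lambda$.

\begin{lem}\label{lem:ineq}
Put $C=\sum_{k\in\Z}q_i^{|k|/2}$. Then $q_i^{-B/2}\le C^2q_i^{-A/2}$ on every
block.
\end{lem}
\begin{proof}
Let $(u_{h',h})$ be an irreducible representation of $SU_{q_i}(2)$ in an
orthonormal weight basis. Its conjugate representation is given by the unitary
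matrix $(q_i^{(h-h')/2}u_{h',h}^*)$. Hence $\|u_{h+2k,h}\|\le\min(1,q_i^k)$.

It follows that the $k$-th diagonal of the matrix
$(q_i^{-h'/4}u_{h',h}\,q_i^{h/4})$ has norm at most $q_i^{|k|/2}$. Thus
$\|q_i^{-X/4}V_i\,q_i^{X/4}\|\le C$ on every block, that is,
$V_i^*q_i^{-X/2}V_i\le C^2q_i^{-X/2}$. Now conjugate by $V_v$.
\end{proof}

\begin{lem}\label{lem:nec}
If $B(\cH_{v'})$ has a normal stationary state $\nu$, then $d>0$.
\end{lem}
\begin{proof}
Put $\psi_n=\phi^{*n}\oti\nu$ and $\|x\|_n=\psi_n(x^*x)^{1/2}$. Under $\psi_n$,
the operator $Z$ has the law of a random walk on $\Z$ at time $n$. Its steps
are not constant, because $\phi$ is generating and $Z$ has eigenvalues of both
signs. So $|Z|\to\infty$ in probability.

Let $Y$ denote either side of \eqref{eq:A}. The laws of $D_v$ and
$V_v^*D_vV_v$ do not depend on $n$. The right hand side shows that
$|Y|\to\infty$ in probability and that $\|1_{Y<0}-1_{Z<0}\|_n\to0$. The left
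hand side then shows that $\|1_{A<-L}-1_{Y<0}\|_n\to0$. Treating \eqref{eq:B}
in the same way, we obtain, for every real $L$,
\begin{equation}\label{eq:signs}
\|1_{A<-L}-1_{Z<0}\|_n\to0,\qquad\|1_{B>L}-1_{Z<0}\|_n\to0 .
\end{equation}

By Lemma~\ref{lem:ineq},
\[
1_{A<-L}1_{B>L}1_{A<-L}
\le q_i^{L/2}\,1_{A<-L}\,q_i^{-B/2}\,1_{A<-L}\le C^2q_i^{L}.
\]
Together with \eqref{eq:signs}, this gives
\[
\limsup_n\psi_n(1_{Z<0})=\limsup_n|\psi_n(1_{B>L}1_{A<-L})|\le Cq_i^{L/2}.
\]
Hence $\psi_n(1_{Z<0})\to0$. Using \eqref{eq:signs} again, we see that
$A\to+\infty$ and $B\to-\infty$ in probability.

For $t>0$ the function $g_t(x)=x/(x+t)$ is operator monotone. Therefore
\[
G_n(t)=\psi_n\bigl(g_t(C^2q_i^{-A/2})-g_t(q_i^{-B/2})\bigr)\ge0,
\]
and we have just shown that $G_n(t)\to1$ for each $t$. On the other hand,
$\log x=\int_0^\infty(g_t(x)-g_t(1))\,dt/t$, and the integrand has constant
sign. Fubini's theorem and Lemma~\ref{lem:mean} give
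\[
\int_0^\infty G_n(t)\,\frac{dt}t=2\log C+nd\log q_i^{-1}.
\]
The left hand side tends to infinity by Fatou's lemma. So $d>0$.
\end{proof}

\begin{thm}\label{thm:drift}
Let $\phi$ be a generating normal state on $R(G_q)$ with finite first moment.
Then
\[
\{\alpha>0\mid w_\phi\,\alpha<0\}=\{\alpha>0\mid(m_\phi,\alpha)>0\}.
\]
In particular, $\Hp=\C$ if and only if $-m_\phi$ lies in the closed dominant
chamber. Every $w\in W$ equals $w_\phi$ for a finitely supported generating
state $\phi$.
\end{thm}
\begin{proof}
Put $I(w)=\{\alpha>0\mid w\alpha<0\}$. In the notation above,
$I(v')=I(v)\cup\{\gamma\}$. The right hand side in the theorem equals $I(w_1)$,
where $w_1$ is the shortest element for which $-w_1m_\phi$ is dominant.

Apply Lemma~\ref{lem:suff} along a reduced expression of $w_1$, from right to
left. This gives a normal stationary state on $B(\cH_{w_1})$, so
$w_1\preceq w_\phi$ by Theorem~\ref{thm:cell}. Next apply Lemma~\ref{lem:nec}
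along a reduced expression of $w_\phi$. This gives $I(w_\phi)\subset I(w_1)$,
so $\ell(w_\phi)\le\ell(w_1)$. Hence $w_\phi=w_1$.

Given $w$, take a regular dominant weight $\lambda$ and the vector state
$\omega$ of a unit vector of weight $-w^{-1}\lambda$. Let $\phi_0$ be a state
whose support is the sum of the fundamental blocks. For small $\epsilon>0$, the
state $\phi=(1-\epsilon)\omega+\epsilon\phi_0$ is generating and has
$w_\phi=w$.
\end{proof}

\section{A counterexample with commutative fusion rules}

Let $\bG=\prod_{n\ge1}SU_q(2)$, so that $\CG=\bigotimes_nC(SU_q(2))$. It is
co-amenable and its fusion rules are commutative. Its maximal quantum subgroup
of Kac type is the product of the maximal tori, and
$\CKG=\bigotimes_nC(T\backslash SU_q(2))$.

The blocks of $\RG$ are $\bigotimes_nB(H_{\lambda_n})$, where $(\lambda_n)$ is
a finitely supported sequence in $\Z_+$. A product of normal states, almost all
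equal to $\he$, is a normal state on $\RG$. Such states are convolved
coordinatewise. Let $\cR_N\subset\RG$ be the von Neumann subalgebra of elements
depending only on the first $N$ coordinates.

We construct a walk that remembers one bit of its initial state, although no
finite set of coordinates reveals that bit. The bit is masked by a random key,
which is stored in the next coordinate. Later that key is masked in the same
way, and so on.

\subsection{A Markov chain.}
Let $\dn$ and $\up$ be the vector states of $\xi_+$ and $\xi_-$ on
$R(SU_q(2))$. We write their convolution products as words. The state $\up^k$
is supported on the block of highest weight $k$.

Let $\epsilon_j$ be the vector state of $e_j\in\ell^2$. By \eqref{eq:rho},
\begin{align*}
\dn*\epsilon_j&=(1-q^{2j})\epsilon_{j-1}+q^{2j}\epsilon_j,\\
\up*\epsilon_j&=(1-q^{2j+2})\epsilon_{j+1}+q^{2j+2}\epsilon_j .
\end{align*}
Thus a word $\omega$, read from right to left, drives a Markov chain on $\Z_+$
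started at $0$. Let $F_j\in R(SU_q(2))$ be the image under
$\Theta_{\epsilon_0}$ of the projection onto $\C e_j$. Then $F_j\ge0$,
$\sum_jF_j=1$, and $\omega(F_j)$ is the probability that the chain ends at $j$.

Let $S=\sum_{j\ge1}S_j$, where the $S_j$ are independent and
$\bP(S_j\ge k)=q^{2jk}$. This variable has finite mean. It dominates the number
of steps lost in a run of letters $\up$, and also the number lost at positive
levels in a run of letters $\dn$. Using an independent copy of $S$ for each
run, we can therefore realize the chain so that
\begin{equation}\label{eq:runs}
\begin{aligned}
&\up^k\text{ takes }0\text{ into }[k-S,k],\\
&\dn^k\text{ takes }j\text{ to at most }\max(j-k+S,0).
\end{aligned}
\end{equation}

\subsection{Construction of the state.}
Put $\eta_n=2^{-n}/100$. Choose $p_n>0$ with $p_{n+1}\le\eta_np_n$ and
$\sum_n(p_n+p_{n+1})=1$. Consider independent random steps. Each has
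\emph{type} $n$ with probability $p_n$, and type $n'$ with probability
$p_{n+1}$. Let $\tau_n$ be the time of the first step of type $n$.

Choose positive integers $t_n$ and $L_n$ with $\bP(\tau_n>t_n)\le\eta_n$ and
$\bP(S\ge L_n)\le\eta_n$. Put
\[
g_n(r)=L_{n+1}(t_{n+1}+1)^r .
\]
Starting from $Q_1=L_1$, choose integers recursively so that
\[
R_n\ge t_{n+1}^2(4Q_n+1)/\eta_n,\qquad Q_{n+1}=t_{n+1}\,g_n(R_n).
\]
Each step is a product state, equal to $\he$ in the coordinates not mentioned.
\begin{itemize}
\item A step of type $n$ has a \emph{label} $r$, uniform in $\{1,\dots,R_n\}$.
It is $\up^r\dn^{D_n}$ in coordinate $n$ and $\up^{g_n(r)}$ in coordinate
$n+1$.
\item A step of type $n'$ is $\up$ or $\dn$ in coordinate $n$, with equal
probabilities.
\end{itemize}

It remains to choose $D_n$. In coordinate $n$, let $U_l$ be the number of
letters $\up$ between the runs $\dn^{D_n}$ of the $l$-th and $(l+1)$-st steps
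of type $n$. The $U_l$ are independent, identically distributed and integrable,
and their law does not depend on $D_n$. Let $S^{(l)}$ be independent copies of
$S$. By the law of large numbers, we can choose $D_n$ so that
\begin{equation}\label{eq:D}
\bP\Bigl(\sum_{l=1}^k(U_l+S^{(l)})\le kD_n\text{ for all }k\Bigr)\ge1-\eta_n .
\end{equation}

Let $\phi$ be the mean of one step. For every $n$ it dominates a multiple of
the trace on the fundamental block of coordinate $n$. Hence $\phi$ is
generating.

For $b\in\{0,1\}$, let $\theta_b$ be the state $\up^{bL_1}$ in coordinate $1$.
Then $\theta_b*\phi^{*k}$ is the mean of the random product state
$\omega_{b,k}$ obtained by convolving $\theta_b$ with the first $k$ steps.

Let $\Omega$ be the event that, for all $n$, we have $\tau_n\le t_n$ and no
step of type $n+1$ or $n'$ precedes $\tau_n$. It depends only on the types, and
$\bP(\Omega)\ge0.97$. Let $r_n$ be the label of the step at time $\tau_n$. Put
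$a_1=bL_1$. Let $a_{n+1}$ be the sum of $g_n(r)$ over the labels $r$ of those
steps of type $n$ that occur before $\tau_{n+1}$ and no later than $k$.

On $\Omega$, the number $a_n$ is a multiple of $L_n$ in $[0,Q_n]$. Moreover,
coordinate $n$ of $\omega_{b,k}$ is
\begin{equation}\label{eq:word}
\up^{a_n}\quad\text{if }k<\tau_n,\qquad
\up^{a_n+r_n}\dn^{D_n}\mathsf w_n\quad\text{if }k\ge\tau_n,
\end{equation}
where the word $\mathsf w_n$ does not involve $b,r_1,r_2,\dots$.

\begin{lem}\label{lem:hide}
If $y\in\Hp\cap\cR_N$ and $0\le y\le1$, then
$|\theta_1(y)-\theta_0(y)|\le0.05$.
\end{lem}
\begin{proof}
Take $k\ge t_N$. Since $y$ is harmonic, $\theta_b(y)$ is the mean of
$\omega_{b,k}(y)$. Condition on all the random choices except $r_1,\dots,r_N$,
and suppose that $\Omega$ occurs. By \eqref{eq:word}, $\omega_{b,k}(y)$ is then
a function of $(a_n+r_n)_{n\le N}$, and this function does not depend on $b$.

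Given $r_1,\dots,r_{n-1}$, the variable $a_n+r_n$ is uniform on a translate of
$\{1,\dots,R_n\}$ by at most $Q_n$. So, for either $b$, the law of
$(a_n+r_n)_{n\le N}$ is within total variation distance
$\sum_nQ_n/R_n\le0.01$ of the uniform law on $\prod_{n\le N}\{1,\dots,R_n\}$.
The two conditional means thus differ by at most $0.02$. The complement of
$\Omega$ contributes at most $0.03$.
\end{proof}

\begin{lem}\label{lem:read}
There is $y\in\Hp$ with $0\le y\le1$ and $\theta_1(y)-\theta_0(y)\ge0.88$.
\end{lem}
\begin{proof}
We define a measurement on $\RG$. First observe the block $(\lambda_n)$, and
let $N+1$ be the last index with $\lambda_{N+1}\ne0$. Then apply the
measurement $(F_j)_j$ in each coordinate $n\le N$, with outcome $j_n$. Put
$\hat a_{N+1}=\lambda_{N+1}$, and do the following for $n=N,\dots,1$.
\begin{itemize}
\item Expand $\hat a_{n+1}/L_{n+1}$ in base $t_{n+1}+1$. Let $\hat r_n$ be the
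unique position of a non-zero digit with $|\hat r_n-j_n|\le Q_n$.
\item Let $\hat a_n$ be the multiple of $L_n$ in
$[\,j_n-\hat r_n,\ j_n-\hat r_n+L_n)$.
\end{itemize}
If any instruction is not well defined, put $\hat a_1=0$. In each block, sum
the operators $F_{j_1}\oti\cdots\oti F_{j_N}\oti1$ over the outcomes with
$\hat a_1=L_1$. This defines $x\in\RG$ with $0\le x\le1$.

Let $k\ge t_1$ and perform the measurement in the state $\omega_{b,k}$. We
claim that $\hat a_1=a_1$ with probability at least $0.94$. The outcomes $j_n$
are realized by the Markov chains above. Besides $\Omega$, we require the
following for all $n$.
\begin{enumerate}
\item Among the first $t_{n+1}$ steps, any two of type $n$ have labels that
differ by more than $2Q_n$.
\item The event in \eqref{eq:D} occurs, where $S^{(l)}$ is the copy of $S$
attached to the $l$-th run $\dn^{D_n}$.
\item The copy of $S$ attached to the initial run $\up^{a_n+r_n}$ is less than
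$L_n$.
\end{enumerate}
For each $n$, each condition fails with probability at most $\eta_n$. So all
the requirements hold with probability at least $0.94$. Suppose that they do.

By \eqref{eq:word}, we have $\tau_N\le k<\tau_{N+1}$ and
$\hat a_{N+1}=a_{N+1}$. Fix $n\le N$, and let $z_l$ be the level of the chain
after it has read the $l$-th run $\dn^{D_n}$, counted from the left. Put
$z_l=0$ if that run occurs after time $k$. By \eqref{eq:runs},
\[
z_l\le\max(z_{l+1}+U_l+S^{(l)}-D_n,0).
\]
Iterating and using (2), we get $z_1=0$. Then (3) gives
\[
a_n+r_n-L_n<j_n\le a_n+r_n .
\]

Suppose that $\hat a_{n+1}=a_{n+1}$. The sum defining $a_{n+1}$ has at most
$t_{n+1}$ terms. So the positions of the non-zero digits are exactly the labels
occurring in it, and $r_n$ is one of them. Since $L_n\le Q_n$, we have
$|r_n-j_n|\le Q_n$, and (1) gives $\hat r_n=r_n$. Hence $\hat a_n=a_n$. The
claim follows by induction.

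We have shown that $\theta_1(P_\phi^k(x))\ge0.94$ and
$\theta_0(P_\phi^k(x))\le0.06$ for all $k\ge t_1$. Take for $y$ a weak cluster
point of the Ces\`aro means of $P_\phi^k(x)$.
\end{proof}

\begin{thm}\label{thm:counter}
Let $\bG$ and $\phi$ be as above. For every stationary state $\nu$ on $\CKG$ or
on $\CG$, the range of $\Theta_\nu$ is contained in a proper von Neumann
subalgebra of $\Hp$.
\end{thm}
\begin{proof}
Since $P_\phi$ preserves $\cR_N$, the spaces $\Hp\cap\cR_N$ form an increasing
sequence of von Neumann subalgebras of $\Hp$. Let $M$ be the weak closure of
their union. By the Kaplansky density theorem, the estimate of
Lemma~\ref{lem:hide} holds for all positive contractions in $M$. Hence
$M\neq\Hp$ by Lemma~\ref{lem:read}.

If an element of $\CG$ belongs to the first $N$ tensor factors, then its image
under $\beta$ has first leg in $\cR_N$. Such elements are norm dense in both
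$\CKG$ and $\CG$. So the range of $\Theta_\nu$ lies in $M$.
\end{proof}

\end{document}
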